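\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\epsilon}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title{The Bohr problem and extreme amenability for simply connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two questions which ask whether characters are the only
obstruction to recurrence: the Bohr problem on difference sets of syndetic
sets, and Glasner's problem on fixed points of groups without characters.

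Glasner's problem is answered affirmatively for all connected, locally path
connected nilpotent groups whose fundamental group has finite rank: such a
group is extremely amenable if and only if it has no non-trivial continuous
character. This covers every simply connected abelian Polish group. It also
shows that a topological vector space is extremely amenable if and only if
its dual is zero.

For the Bohr problem we prove that a convex subset of a topological vector
space which meets every Bohr$_0$-set is a set of topological recurrence of
every order, and that the difference set of a syndetic set of integers meets
every Bohr--Hamming ball whose radius is at least the syndeticity constant.
All of these results come from a nonlinear form of Carath\'eodory's theorem,
which is proved by splitting necklaces.
\end{abstract}

\maketitle

\section{Introduction}

Characters give the simplest way to prevent a group element from returning
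an open set to itself. Two old problems ask whether there is any other way.
We first recall them, and then state our results.

\subsection{The Bohr problem}

Let $G$ be a topological group. A \emph{character} of $G$ is a continuous
homomorphism $G\to\T=\R/\Z$. We write $\|t\|$ for the distance from $t\in\T$
to $0$. For abelian $G$, a subset is \emph{syndetic} if finitely many of its
translates cover $G$. It is a \emph{Bohr$_0$-set} if it contains
$\{x: \|\chi_i(x)\|<\ep,\ 1\le i\le k\}$ for some characters
$\chi_1,\ldots,\chi_k$ and some $\ep>0$. The following problem goes back to
Veech \cite{V68} and is usually named after Katznelson \cite{Kaz}.

\medskip
\noindent{\bf Problem A:} \emph{Is $S-S$ a Bohr$_0$-set for every syndetic
$S\subset\Z$? Equivalently, is every set which meets all Bohr$_0$-sets a set
of topological recurrence?}
\medskip

Huang, Shao and Ye \cite{HSY} formulated the version of order $d$. In it the
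Bohr$_0$-sets are replaced by Nil$_d$ Bohr$_0$-sets, which are the supersets
of the sets of return times of a point of a $d$-step nilsystem to one of its
neighborhoods.

\medskip
\noindent{\bf Problem B:} \emph{Is every set which meets all Nil$_d$
Bohr$_0$-sets a set of $d$-topological recurrence?}
\medskip

They proved the converse implication, and showed that the return sets in
question are Nil$_d$ Bohr$_0$-sets up to a set of density zero. Alweiss
\cite{Alw} gave a negative answer to Problem B for $d\ge2$; see also
\cite{Green}. Problem A has a positive answer for nilsystems \cite{HKM} and
for certain skew products \cite{GKR}, and equivalent forms of it are given in
\cite{Gr23}. By K\v{r}\'i\v{z} \cite{K}, the answer is negative if
``syndetic'' is weakened to ``of positive density''.

\subsection{Glasner's problem}

A topological group is \emph{extremely amenable} if each of its continuous
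actions on a non-empty compact Hausdorff space has a fixed point. Such a
group has no non-trivial character. Glasner \cite{G98} asked about the
converse, and observed that a monothetic counterexample would give a negative
answer to Problem A. We state the problem for abelian groups, as in Pestov
\cite{P}, in a combinatorial and in a dynamical version.

\medskip
\noindent{\bf Problem G-I:} \emph{Let $G$ be an abelian topological group
with no non-trivial character. Is $S-S$ dense in $G$ for every syndetic
$S\subset G$?}

\medskip
\noindent{\bf Problem G-II:} \emph{Is every abelian topological group with no
non-trivial character extremely amenable?}
\medskip

The positive results known to us concern particular families. Most of them
are about the groups $L_0(\mu,H)$ of measurable maps into a group $H$. Herer
and Christensen \cite{HC} treated pathological submeasures. Glasner
\cite{G98}, and independently Furstenberg and Weiss, treated $L_0(\mu,\T)$
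for a non-atomic measure by concentration of measure. Farah and Solecki
\cite{FS} brought in the Borsuk--Ulam theorem. Sabok \cite{Sab} then proved
that $L_0(\mu,H)$ is extremely amenable for every diffuse submeasure $\mu$
and every abelian $H$, and deduced a positive answer to Problem G-II for the
vector spaces $L_0(\mu,\R)$. Further examples are discussed in \cite{Ban,P}.

\subsection{Main results}

We show that a condition on paths and loops is enough. No representation of
the group by functions and no concentration of measure is needed. An abelian
group $\Pi$ has \emph{finite rank} if $\dim_\Q(\Pi\otimes\Q)<\infty$.

\medskip
\noindent{\bf Theorem A:} {\em Let $G$ be a connected, locally path connected
topological group such that $\pi_1(G)$ has finite rank.
\begin{enumerate}
\item If $G$ is abelian, then the following are equivalent for $g\in G$:
\begin{enumerate}
\item $\chi(g)=0$ for every character $\chi$ of $G$;
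\item $g\in\overline{S-S}$ for every syndetic $S\subset G$;
\item $g$ acts as the identity on every minimal $G$-flow.
\end{enumerate}
\item If $G$ is nilpotent, then $G$ is extremely amenable if and only if it
has no non-trivial character.
\end{enumerate}}
\medskip

A path connected Polish group is automatically locally path connected (Lemma
\ref{polish}). So Problems G-I and G-II have a positive answer for
\emph{every simply connected abelian Polish group}. Theorem A also contains
Sabok's theorem (Remark \ref{sabok}), and it settles the case of vector
spaces.

\medskip
\noindent{\bf Corollary B:} {\em Let $V$ be a real topological vector space.
A vector $v\in V$ acts as the identity on every minimal $V$-flow if and only
if every continuous linear functional vanishes at $v$. In particular, $V$ is
extremely amenable if and only if $V^*=\{0\}$.}
\medskip

This applies to $L^p[0,1]$ with $0<p<1$, to the quotients of $H^p$ by its
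proper closed weakly dense subspaces, and to all the other spaces with
trivial dual in \cite{KPR}. In Ribe's space \cite{Ribe}, which is an
extension of $\ell^1$ by a line on which every functional vanishes, it shows
that this line acts trivially on all minimal flows.

In vector spaces we can pass from points to convex sets. There Problems A and
B both have a positive answer.

\medskip
\noindent{\bf Theorem C:} {\em Let $V$ be a real topological vector space and
let $K\subset V$ be a finite union of convex sets. The following are
equivalent:
\begin{enumerate}
\item $K$ meets every Bohr$_0$-set of $V$;
\item $K$ is a set of topological recurrence;
\item $K$ is a set of $d$-topological recurrence for every $d\in\N$.
\end{enumerate}}
\medskip

For $\Z$ the method gives a bound which depends only on the number of colors.

\medskip
\noindent{\bf Theorem D:} {\em Let $\Z=A_1\cup\ldots\cup A_r$. Let
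$1,\alpha_1,\ldots,\alpha_m$ be linearly independent over $\Q$, let
$v_1,\ldots,v_m\in\R$ and let $\eta>0$. Then there are $i\le r$ and
$n\in A_i-A_i$ such that
$$\|n\alpha_j-v_j\|<\eta\quad\text{for all but at most $r-1$ indices } j.$$
In particular, if $r$ translates of $S$ cover $\Z$, then such an $n$ exists
in $S-S$.}
\medskip

The set of $n$ which satisfy these inequalities with at most $k$ exceptions
is called a \emph{Bohr--Hamming ball} of radius $k$. Such balls meet all
Bohr$_0$-sets of small rank, and for each $k$ some of them miss the
difference set of a set of density close to $1/2$; see Griesmer \cite{Gr21}.
They are therefore natural candidates for a negative answer to Problem A.
Theorem D excludes them, whatever their center and dimension. For the center
$(1/2,\ldots,1/2)$, a bound of this kind follows from Lov\'asz's theorem on
Kneser graphs, as in \cite{K}.

\medskip
Theorems A, C and D are all deduced from the next result. For a subset $U$ of
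an abelian group put $U^{(n)}=U+\ldots+U$, with $n$ summands. If $0\in U$, we
say that a path $\gamma:[0,1]\to G$ \emph{has at most $M$ steps in $U$} if
$[0,1]$ can be divided into at most $M$ consecutive closed intervals such
that $\gamma(b)-\gamma(a)\in U$ whenever $a\le b$ lie in the same interval.

\medskip
\noindent{\bf Theorem E:} {\em Let $G$ be an abelian topological group, let
$0\in U\subset G$, and let $\beta$ be a path from $0$ to $g$. Assume that for
some prime $q$ the path $s\mapsto q\beta(s)$ is homotopic, with fixed
endpoints, to a path which has at most $q$ steps in $U$. Then for every
$n\in\N$ and every continuous map $F:G\to\R^n$ there are $x\in G$ and
$w\in U^{(n)}$ such that
$$F(x+g-w)=F(x).$$}

In a vector space the assumption says roughly that $g\in\conv U$, and for
linear $F$ the conclusion is a form of Carath\'eodory's theorem. The point is
that the number of summands is still $n$ when $F$ is only continuous.

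\begin{rem}
The idea of using a Borsuk--Ulam theorem to produce fixed points is due to
Farah and Solecki \cite{FS}, and Sabok \cite{Sab} used it for cyclic groups
of large prime order. The parametrization of the splittings of a necklace by
a join is that of Alon \cite{Alon}. Stable word length is a standard tool of
metric geometry. What we add is to treat a path in the group as the necklace,
to turn each splitting equivariantly into a closed polygon (Lemma
\ref{closing}), and to use only one side of that polygon.
\end{rem}

\subsection{Further questions}

We do not decide Problem A for $\Z$, nor Problem G for arbitrary abelian
groups. The finite rank of $\pi_1(G)$ is used once, in Lemma \ref{lift}, to
separate a point from a closed subgroup of a Banach space by a character.
This is impossible for general closed subgroups \cite{Ban}.

\medskip
\noindent{\bf Question 1:} \emph{Let $H$ be a weakly dense closed subgroup of
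a Banach space $B$. Must $B/H$ be extremely amenable?}
\medskip

The proof of Theorem E moves points continuously, and we do not know how to
carry it out in a lattice.

\medskip
\noindent{\bf Question 2:} \emph{For each $r$, is there $k$ such that for
every $m$, every $r$-coloring of $\Z^m$ has two points of the same color
whose difference equals $1$ in all but at most $k$ coordinates?}

\subsection{Organization of the paper}

Section \ref{sec-pre} collects the facts we need about flows, paths and
joins. Theorem E is proved in Section \ref{sec-E}. The remaining three
sections depend on it but not on each other. They contain the proofs of
Theorem A and Corollary B, of Theorem C, and of Theorem D.

\section{Preliminaries}\label{sec-pre}

Topological groups are not assumed to be Hausdorff. Abelian groups are
written additively, and $|\cdot|$ is the maximum norm on $\R^n$.

\subsection{Flows and recurrence}

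A \emph{$G$-flow} is a jointly continuous action $(g,z)\mapsto T^gz$ of $G$
on a non-empty compact Hausdorff space $X$. It is \emph{minimal} if all
orbits are dense. Every flow contains a minimal one. For abelian $G$, a set
$R\subset G$ is a \emph{set of $d$-topological recurrence} if for every
minimal $G$-flow $X$ and every non-empty open $O\subset X$ there is $g\in R$
with
$$O\cap T^{-g}O\cap\ldots\cap T^{-dg}O\ne\emptyset .$$
For $d=1$ we say \emph{set of topological recurrence}.

We encode open sets and syndetic sets by maps into a cube. Call
$h=(h_1,\ldots,h_r):G\to[0,1]^r$ a \emph{test map} if it is uniformly
continuous and for each $x\in G$ there is $l$ with $h_l(x)=1$.

\begin{lem}\label{test}
Let $G$ be an abelian topological group.
\begin{enumerate}
\item Let $X$ be a minimal $G$-flow and let $O\subset X$ be non-empty and
open. There is a test map $h$ such that for all $x\in G$, $P\subset G$ and
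$l$: if $h_l(x+b)>0$ for every $b\in P$, then
$\bigcap_{b\in P}T^{-b}O\neq\emptyset$.
\item Let $S\subset G$ be syndetic and let $W$ be a neighborhood of $0$.
There is a test map $h$ such that for all $x,y\in G$ and $l$: if $h_l(x)>0$
and $h_l(y)>0$, then $y-x\in S-S+W$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a continuous $f:X\to[0,1]$ which vanishes outside $O$ and equals $1$
on a non-empty open set $O'$. By minimality and compactness,
$X=\bigcup_{l=1}^rT^{-a_l}O'$ for some $a_l\in G$. Fix $z\in X$ and put
$h_l(x)=f(T^{x+a_l}z)$. Joint continuity and compactness give
$\sup_{z'\in X}|f(T^wz')-f(z')|\to0$ as $w\to0$. Hence $h$ is uniformly
continuous, and so it is a test map. If $h_l(x+b)>0$ for all $b\in P$, then
$T^{x+a_l}z\in\bigcap_{b\in P}T^{-b}O$.

(2) Write $G=\bigcup_{l=1}^r(S+a_l)$. Take a continuous invariant
pseudometric $\rho$ on $G$ with $\{w:\rho(w,0)<2\}\subset W$, and put
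$h_l(x)=\max\{0,1-\rho(x,S+a_l)\}$.
\end{proof}

\subsection{Paths}\label{paths}

For a topological group $G$, let $\widetilde G$ be the set of homotopy
classes $[\beta]$, with fixed endpoints, of paths which start at the
identity. It is a group under the pointwise operation. The endpoint map
$p:\widetilde G\to G$ is a homomorphism with kernel $\pi_1(G)$, and it is
onto when $G$ is path connected. A continuous homomorphism $\phi:G\to A$
induces a homomorphism $\widetilde\phi:\widetilde G\to\widetilde A$. We put
no topology on $\widetilde G$.

Let $G$ be abelian, and let $\beta_1,\ldots,\beta_M$ be paths from $0$. We
may reparametrize $\beta_j$ so that it moves only during $[(j-1)/M,j/M]$.
This shows that $[\beta_1]+\ldots+[\beta_M]$ is the class of the path which
runs through translates of $\beta_1,\ldots,\beta_M$ one after another.

\begin{lem}\label{polish}
A path connected Polish group is locally path connected.
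\end{lem}

\begin{proof}
The paths which start at the identity form a Polish group under the pointwise
operation and uniform convergence. The endpoint map is a continuous
homomorphism onto $G$, so it is open by the open mapping theorem for Polish
groups \cite[Section 1.2]{BK}. Thus, for each neighborhood $W$ of the
identity, the points which can be joined to the identity inside $W$ form a
neighborhood of the identity. By translation, path components of open sets
are open.
\end{proof}

\subsection{Joins and the Borsuk--Ulam theorem}\label{join}

Let $q$ be a prime and let $N\in\N$. Consider the pairs $(s,t)$, where
$$0=s_0\le s_1\le\ldots\le s_{N+1}=1,\qquad t_0,\ldots,t_N\in\Z/q\Z .$$
We view $(s,t)$ as a splitting of $[0,1]$ in which the piece $[s_a,s_{a+1}]$
has the label $t_a$. Let $E_N$ be the quotient space obtained by forgetting
$t_a$ whenever $s_a=s_{a+1}$. It is the join of $N+1$ copies of $\Z/q\Z$, so
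it is $(N-1)$-connected. Let $\sigma:E_N\to E_N$ subtract $1$ from every
label. This defines an action of $\Z/q\Z$, and each $s_a$ is a continuous
$\sigma$-invariant function on $E_N$.

We use Dold's theorem \cite{Dold}, \cite[Section 6.2]{Mat}: for a non-trivial
finite group $\Gamma$, there is no $\Gamma$-equivariant continuous map from a
$k$-connected $\Gamma$-space to a finite free $\Gamma$-complex of dimension
at most $k$. The following consequence is due to B\'ar\'any, Shlosman and
Sz\H{u}cs \cite{BSS}.

\begin{lem}\label{BU}
If $N=n(q-1)$, then every continuous map $\Phi:E_N\to\R^n$ is constant on
some $\sigma$-orbit.
\end{lem}

\begin{proof}
Let $Y=\{(y_i)_{i\in\Z/q\Z}\in(\R^n)^q:\sum_iy_i=0\}$, a space of dimension
$N$. Since $q$ is prime, the cyclic shift acts freely on the unit sphere of
$Y$. The map
$$e\mapsto\Big(\Phi(\sigma^ie)-\frac1q\sum_{j=0}^{q-1}\Phi(\sigma^je)\Big)_{i}$$
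from $E_N$ to $Y$ is equivariant. If it had no zero, normalizing it would
give an equivariant map from $E_N$ to a free sphere of dimension $N-1$. This
contradicts Dold's theorem.
\end{proof}

\section{Necklaces and closed polygons: Proof of Theorem E}\label{sec-E}

The idea is as follows. A splitting of $[0,1]$ cuts a path from $0$ to $qg$
into $q$ shares $w_0,\ldots,w_{q-1}$, whose sum is $qg$. So the elements
$g-w_i$ are the sides of a closed $q$-gon. We first show that this polygon
can be placed in $G$, continuously in the splitting, so that relabeling only
rotates its vertices. By Lemma \ref{BU}, $F$ is then constant on the vertices
of one of the polygons. Finally, one of its sides involves few pieces.

\subsection{Some preparations}

Throughout this section $G$ is an abelian topological group and $E=E_N$. For
a path $\gamma$ in $G$ and a point $e=(s,t)\in E$, define
$$w^\gamma(e)=\sum_{a:\ t_a=0}\big(\gamma(s_{a+1})-\gamma(s_a)\big).$$
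Degenerate pieces contribute $0$, so $w^\gamma:E\to G$ is well defined and
continuous. The value $w^\gamma(\sigma^ie)$ is the same sum taken over the
pieces with label $i$. Hence
\begin{equation}\label{total}
\sum_{i=0}^{q-1}w^\gamma(\sigma^ie)=\gamma(1)-\gamma(0).
\end{equation}

\begin{lem}\label{closing}
Let $\beta$ be a path from $0$ to $g$, and let $\gamma$ be homotopic to
$q\beta$ with fixed endpoints. Then there is a continuous map $y:E\to G$ such
that
\begin{equation}\label{polygon}
y(\sigma e)-y(e)=g-w^\gamma(e)\qquad\text{for all } e\in E.
\end{equation}
\end{lem}

\begin{proof}
Let $(\gamma_\tau)_{\tau\in[0,1]}$ be a homotopy with fixed endpoints from
$\gamma_0=q\beta$ to $\gamma_1=\gamma$. Put
$c_\tau(e)=g-w^{\gamma_\tau}(e)$. This is jointly continuous in $(\tau,e)$,
and by \eqref{total}
\begin{equation}\label{cocycle}
\sum_{i=0}^{q-1}c_\tau(\sigma^ie)=0\qquad\text{for all }\tau\text{ and }e .
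\end{equation}
We have to write $c_1$ in the form $y\circ\sigma-y$.

\medskip
\noindent{\bf Step 1.} We do this first for $c_0$. Write
$b_i=w^\beta(\sigma^ie)$. Then $b_q=b_0$, $\sum_{i=0}^{q-1}b_i=g$ and
$c_0(e)=g-qb_0$. Put $y_*(e)=-\sum_{i=0}^{q-1}ib_i$. We get
$$y_*(\sigma e)-y_*(e)=-\sum_{i=1}^{q}(i-1)b_i+\sum_{i=1}^{q-1}ib_i
=-(q-1)b_0+\sum_{i=1}^{q-1}b_i=g-qb_0=c_0(e).$$

\medskip
\noindent{\bf Step 2.} Now we treat $c_1-c_0$, using the cut points of $e$ as
values of the homotopy parameter. For $0\le a\le N$ let
$$\delta_a(e)=c_{s_{a+1}(e)}(e)-c_{s_a(e)}(e).$$
These maps are continuous, and $\sum_{a=0}^N\delta_a=c_1-c_0$. Since $s_a$
and $s_{a+1}$ are $\sigma$-invariant, \eqref{cocycle} gives
\begin{equation}\label{cocycle2}
\sum_{i=0}^{q-1}\delta_a(\sigma^ie)=0 .
\end{equation}
Moreover, if $s_a(e)=s_{a+1}(e)$, then $\delta_a$ vanishes on the whole orbit
of $e$.

Let $(s,t)$ represent $e$, regard $t_a$ as an integer in $\{0,\ldots,q-1\}$,
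and put
$$y_a(s,t)=-\sum_{i=0}^{t_a-1}\delta_a(\sigma^ie).$$
This is continuous in $s$ for each $t$. The label $t_a$ is determined by $e$
unless $s_a=s_{a+1}$, and in that case the sum is $0$ whatever $t_a$ is. So
$y_a$ defines a continuous map on the quotient space $E$.

If $t_a\ge1$, then the $a$-th label of $\sigma e$ is $t_a-1$. Hence
$y_a(\sigma e)=-\sum_{i=1}^{t_a-1}\delta_a(\sigma^ie)=y_a(e)+\delta_a(e)$.
If $t_a=0$, then $y_a(e)=0$ and the $a$-th label of $\sigma e$ is $q-1$.
Hence, by \eqref{cocycle2},
$y_a(\sigma e)=-\sum_{i=1}^{q-1}\delta_a(\sigma^ie)=\delta_a(e)$. In both
cases $y_a(\sigma e)-y_a(e)=\delta_a(e)$.

Therefore $y=y_*+\sum_{a=0}^Ny_a$ satisfies \eqref{polygon}.
\end{proof}

\subsection{Proof of Theorem E}

Let $\gamma$ be a path which is homotopic to $q\beta$ and has at most $q$
steps in $U$. Put $N=n(q-1)$, and let $y:E_N\to G$ be given by Lemma
\ref{closing}. By Lemma \ref{BU}, applied to $F\circ y$, there is
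$e=(s,t)\in E_N$ such that $F(y(\sigma^ie))$ does not depend on $i$.

Cut $[0,1]$ at $s_1,\ldots,s_N$ and at the points, at most $q-1$ in number,
which separate the steps of $\gamma$. We obtain at most
$$N+q=(n+1)q-n<(n+1)q$$
non-degenerate intervals. Each of them lies in one piece of $e$, and we give
it the label of that piece. Each of them also lies in one step, so the
increment of $\gamma$ over it belongs to $U$.

Some label $i$ is given to at most $n$ of these intervals. The element
$w=w^\gamma(\sigma^ie)$ is the sum of the increments of $\gamma$ over the
intervals with label $i$. As $0\in U$, we get $w\in U^{(n)}$. Put
$x=y(\sigma^ie)$. By \eqref{polygon}, $x+g-w=y(\sigma^{i+1}e)$, and so
$F(x+g-w)=F(x)$. \qed

\subsection{The case of a vector space}

A subset $U$ of a real vector space is \emph{star-shaped} if it is non-empty
and $\lambda U\subset U$ for all $\lambda\in[0,1]$.

\begin{cor}\label{cara}
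Let $V$ be a real topological vector space and let $U\subset V$ be
star-shaped. Let $v=\sum_{j=1}^m\lambda_ju_j$, where $u_j\in U$,
$\lambda_j>0$ and $\sum_j\lambda_j<1$. Then for every continuous
$F:V\to\R^n$ there are $x\in V$ and $w\in U^{(n)}$ with $F(x+v-w)=F(x)$.
\end{cor}

\begin{proof}
Take a prime $q$ with $q\sum_j\lambda_j+m\le q$. Let $\gamma$ be the
polygonal path from $0$ to $qv$ whose successive sides are $q\lambda_ju_j$.
Divide the $j$-th side into $\lceil q\lambda_j\rceil$ equal parts. On each
part the increments of $\gamma$ lie in $[0,1]u_j\subset U$. So $\gamma$ has
at most $\sum_j\lceil q\lambda_j\rceil\le q$ steps in $U$. Any two paths in
$V$ with the same endpoints are linearly homotopic. Now apply Theorem E with
$\beta(s)=sv$.
\end{proof}

\begin{rem}
The number $n$ of summands cannot be lowered. To see this, let $F$ be the
identity of $\R^n$, let $U$ be the union of the coordinate axes, and let
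$v=(1,\ldots,1)$.

In Theorem E it is not enough that some short path joins $0$ to $qg$; the
homotopy class matters. A counterexample is $G=\T$, $g=1/2$, $q=2$ and
$U=\{0\}$, with $F$ an embedding of $\T$ in $\R^2$.
\end{rem}

\section{Stable length and characters: Proof of Theorem A}\label{sec-A}

To apply Theorem E we need a path $\beta$ whose large multiples are homotopic
to short paths. We show that only a character can prevent this.

\subsection{Stable length}

Let $A$ be an abelian topological group and let $W$ be a symmetric
neighborhood of $0$. Let $\widetilde W\subset\widetilde A$ be the set of
classes of paths from $0$ which lie in $W$. This set is symmetric. It
generates $\widetilde A$, because paths are uniformly continuous. Let
$\ell_W$ be the word length on $\widetilde A$ with respect to
$\widetilde W$, and let
$$\nu_W(a)=\lim_{k\to\infty}\frac{\ell_W(ka)}{k}\qquad(a\in\widetilde A).$$
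The limit exists by subadditivity. We have $\nu_W\le\ell_W$,
$\nu_W(a+b)\le\nu_W(a)+\nu_W(b)$ and $\nu_W(ka)=|k|\nu_W(a)$ for $k\in\Z$.

The quotient of $\widetilde A$ by $\{\nu_W=0\}$ is torsion free. So it embeds
in a rational vector space which it spans, and $\nu_W$ extends to a norm on
that space. Taking the completion, we obtain a real Banach space $B$ and a
homomorphism $\iota:\widetilde A\to B$ with $\|\iota(a)\|_B=\nu_W(a)$.

In the next two statements $G$ is a connected, locally path connected group,
not necessarily abelian, such that $\pi_1(G)$ has finite rank. Moreover,
$\phi:G\to A$ is a continuous homomorphism, and $g\in G$ is an element at
which every character of $G$ vanishes.

\begin{lem}\label{lift}
For every symmetric neighborhood $W$ of $0$ in $A$ there is a path $\beta$ in
$A$ from $0$ to $\phi(g)$ with $\nu_W([\beta])<1$.
\end{lem}

\begin{proof}
Let $\psi=\iota\circ\widetilde\phi:\widetilde G\to B$, and let $H$ be the
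closure of $\psi(\pi_1(G))$. Since $\pi_1(G)$ has finite rank, $H$ lies in a
finite dimensional subspace of $B$. The group $G$ is path connected, so there
is $\widetilde g\in\widetilde G$ with $p(\widetilde g)=g$.

\medskip
\noindent{\bf Claim:} $\psi(\widetilde g)\in H$.
\medskip

Suppose that this fails. The span of $H$ and $\psi(\widetilde g)$ is finite
dimensional, and $H$ is a closed subgroup of it. By duality for closed
subgroups of $\R^k$, there is a linear functional $\xi$ on this span with
$\xi(H)\subset\Z$ and $\xi(\psi(\widetilde g))\notin\Z$. Extend $\xi$ to a
bounded functional on $B$ by the Hahn--Banach theorem. As $\xi\circ\psi$ is
integer valued on $\ker p$, the formula
$$\chi(p(a))=\xi(\psi(a))\pmod 1\qquad(a\in\widetilde G)$$
defines a homomorphism $\chi:G\to\T$, and $\chi(g)\ne0$.

We check that $\chi$ is continuous. Given $k\in\N$, choose a neighborhood
$W_1$ of $0$ in $A$ with $W_1^{(k)}\subset W$, and a path connected
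neighborhood $O$ of the identity of $G$ with $\phi(O)\subset W_1$. Join the
identity to a given $z\in O$ by a path $\alpha$ in $O$. The path
$k(\phi\circ\alpha)$ lies in $W$, so $\nu_W(\widetilde\phi[\alpha])\le1/k$.
Thus $\|\chi(z)\|\le\|\xi\|_{B^*}/k$ for all $z\in O$. So $\chi$ is a
character. This contradicts the choice of $g$ and proves the Claim.

By the Claim there is $a\in\pi_1(G)$ with
$\|\psi(\widetilde g)-\psi(a)\|_B<1$. Any path $\beta$ in the class
$\widetilde\phi(\widetilde ga^{-1})$ is as required.
\end{proof}

\begin{prop}\label{key}
With $G$, $\phi$ and $g$ as above, the following hold.
\begin{enumerate}
\item For every uniformly continuous map $h:A\to\R^n$,
$$\inf_{x\in A}|h(x+\phi(g))-h(x)|=0.$$
\item $\phi(g)$ acts as the identity on every minimal $A$-flow.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\ep>0$. Choose a symmetric neighborhood $W$ of $0$ such that
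$|h(x+w)-h(x)|<\ep$ for all $x\in A$ and $w\in W^{(2n)}$. Let $\beta$ be
given by Lemma \ref{lift}. Then $\ell_W(q[\beta])\le q$ for every large prime
$q$. By Subsection \ref{paths}, $q\beta$ is homotopic to a path which runs
through translates of at most $q$ paths lying in $W$. This path has at most
$q$ steps in $U=W+W$. Theorem E gives $x\in A$ and $w\in U^{(n)}=W^{(2n)}$
with $h(x+\phi(g)-w)=h(x)$. Hence $|h(x+\phi(g))-h(x)|<\ep$.

(2) Suppose that $\phi(g)$ moves a point of a minimal flow. This point has an
open neighborhood $O$ with $O\cap T^{-\phi(g)}O=\emptyset$. Let $h$ be the
test map of Lemma \ref{test}(1). By (1) there is $x$ with
$|h(x+\phi(g))-h(x)|<1$. Choose $l$ with $h_l(x)=1$. Then
$h_l(x+\phi(g))>0$, and so $O\cap T^{-\phi(g)}O\ne\emptyset$, a
contradiction.
\end{proof}

\subsection{Proof of Theorem A(1)}

Assume (a). Proposition \ref{key}(2), with $A=G$ and $\phi$ the identity,
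gives (c). To prove (b), let $S$ be syndetic, let $W$ be a neighborhood of
$0$, and let $h$ be the test map of Lemma \ref{test}(2). By Proposition
\ref{key}(1) there is $x$ with $|h(x+g)-h(x)|<1$. If $h_l(x)=1$, then
$h_l(x+g)>0$, so $g\in S-S+W$. As $W$ is arbitrary, $g\in\overline{S-S}$.

Now assume that (a) fails, say $\|\chi(g)\|=3\ep>0$. The set
$S=\{x:\|\chi(x)\|<\ep\}$ is syndetic, and $\|\chi\|\le2\ep$ on
$\overline{S-S}$. So (b) fails. The action of $G$ by translations on
$\overline{\chi(G)}$ is a minimal flow on which $g$ is not the identity. So
(c) fails. \qed

\subsection{Proof of Theorem A(2)}

A non-trivial character gives an action on $\T$ without fixed points.
Conversely, assume that $G$ has no non-trivial character, and let $X$ be a
$G$-flow. Let $G=G_1\supset G_2\supset\ldots\supset G_{d+1}=\{1\}$ be the
lower central series, with the induced topologies. Let $X_j$ be the set of
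points of $X$ fixed by $G_j$. It is closed, and it is $G$-invariant because
$G_j$ is normal. We have $X_{d+1}=X$, and we show by downward induction that
$X_j\ne\emptyset$.

Assume that $X_{j+1}\ne\emptyset$. The group $A=G_j/G_{j+1}$ is abelian, and
it acts continuously on $X_{j+1}$ because the quotient map $G_j\to A$ is
open. Let $Y\subset X_{j+1}$ be a minimal $A$-flow.

The group $A$ is generated by the images of continuous homomorphisms
$G\to A$. For $j=1$ we take the quotient map. For $j\ge2$ we take the maps
$x\mapsto[x,z]G_{j+1}$ with $z\in G_{j-1}$. They are homomorphisms, since
$[xx',z]=x[x',z]x^{-1}[x,z]$ and $G_j$ is central modulo $G_{j+1}$. By
Proposition \ref{key}(2), each of these images acts trivially on $Y$. Hence
so does $A$, and $Y\subset X_j$.

Thus $X_1\neq\emptyset$, that is, $G$ has a fixed point. \qed

\subsection{Proof of Corollary B}

The space $V$ is contractible. It is locally path connected, since it has a
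base of star-shaped neighborhoods of $0$. So a character of $V$ lifts to a
continuous map $\xi:V\to\R$ with $\xi(0)=0$. By uniqueness of lifts $\xi$ is
additive, and hence it is linear. Conversely, if $\xi\in V^*$ and
$\xi(v)\ne0$, then a multiple of $\xi$, taken modulo $1$, is a character
which does not vanish at $v$. The corollary now follows from Theorem A. \qed

\subsection{Some remarks}

\begin{rem}\label{small}
Small loops do no harm. If $\alpha$ is a loop at $0$ lying in $W$, then
$k[\alpha]$ is represented by $\alpha$ traversed $k$ times, so
$\nu_W([\alpha])=0$. Hence in Lemma \ref{lift}, and so in Theorem A, it is
enough to assume the following: for each neighborhood $O$ of the identity,
the quotient of $\pi_1(G)$ by the classes of loops in $O$ has finite rank.
\end{rem}

\begin{rem}\label{sabok}
Let $\mu$ be a diffuse submeasure and let $H$ be an abelian topological
group. Choose finite partitions, each refining the previous one, into sets of
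submeasure less than $2^{-k}$, and order them compatibly. In the completion
of the underlying algebra, their initial segments give a continuous
increasing family $(D_\tau)_{\tau\in[0,1]}$ from the empty set to the whole
space. The maps $f\mapsto f1_{D_\tau}$ contract the completion of
$L_0(\mu,H)$ and preserve its basic neighborhoods of $0$. So this group is
contractible and locally path connected. It has no non-trivial character,
because each neighborhood of $0$ contains subgroups which together generate a
dense subgroup. Thus Theorem A contains the theorem of \cite{Sab}.
\end{rem}

\begin{rem}
Suppose that $\Z$ is embedded densely in an abelian group $G$ which satisfies
the assumptions of Theorem A and has no non-trivial character. If
$S\subset\Z$ is syndetic, then $\overline S$ is syndetic in $G$, so $S-S$ is
dense in $G$. Hence no such group can produce a negative answer to Problem A
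in the way suggested in \cite{G98}.
\end{rem}

\section{Convex sets and multiple recurrence: Proof of Theorem C}
\label{sec-C}

We first show that a convex set which meets all Bohr$_0$-sets contains long
arithmetic progressions $u+c,2u+c,\ldots,Lu+c$, where $c$ lies in the convex
hull of a small neighborhood of $0$. The vector $c$ need not be small. It is
dealt with by Corollary \ref{cara}, and the multiples of $u$ are dealt with
by van der Waerden's theorem.

\subsection{A separation lemma}

\begin{lem}\label{segment}
Let $K\subset V$ be a convex set which meets every Bohr$_0$-set. Let $C$ be
an open convex neighborhood of $0$, and let $L\ge2$. Then there are $u\in V$
and $c\in C$ such that $ju+c\in K$ for all $j\in[1,L]$.
\end{lem}

\begin{proof}
The set $K'=\{Lv-v':v,v'\in K\}$ is convex and non-empty. Suppose that it
misses the open convex set $(L-1)C$. By the Hahn--Banach separation theorem,
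which holds in any topological vector space when one of the sets is open
\cite[Theorem 3.4]{Rud}, there is $\xi\in V^*$ with $\xi\ge1$ on $K'$.

Taking $v=v'$ shows that $b=\inf\xi(K)\ge1/(L-1)>0$. Taking the infimum over
$v$ shows that $\xi(v')\le Lb$ for every $v'\in K$. So $\xi/((L+1)b)$ maps
$K$ into $[1/(L+1),L/(L+1)]$. Then $K$ misses a Bohr$_0$-set, a
contradiction.

Hence $Lv-v'=(L-1)c$ for some $v,v'\in K$ and $c\in C$. With $u=v-c$ we have
$v=u+c$ and $v'=Lu+c$. The lemma follows by convexity.
\end{proof}

\subsection{Proof of Theorem C}

The implication $(3)\Rightarrow(2)$ is trivial.

\medskip
$(2)\Rightarrow(1)$. Let $\chi=(\chi_1,\ldots,\chi_k):V\to\T^k$ be a tuple of
characters and let $\ep>0$. The action of $V$ by translations on
$\overline{\chi(V)}$ is minimal. Apply (2) to the ball of radius $\ep/2$
around $0$. We get $g\in K$ with $\|\chi_i(g)\|<\ep$ for all $i$.

\medskip
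$(1)\Rightarrow(3)$. A finite intersection of Bohr$_0$-sets is a
Bohr$_0$-set. So one of the convex parts of $K$ meets every Bohr$_0$-set, and
we may assume that $K$ is convex. Let $d\in\N$, let $X$ be a minimal
$V$-flow, and let $O\subset X$ be non-empty and open. Let $h:V\to[0,1]^r$ be
the test map of Lemma \ref{test}(1).

By van der Waerden's theorem there is $L\ge2$ such that every $r$-coloring of
$\{0,1,\ldots,L\}$ has a monochromatic progression of length $d+1$. Put
$n=r(L+1)d$. Choose a balanced open neighborhood $U$ of $0$ such that
\begin{equation}\label{unif}
|h(x+w)-h(x)|<1/d\qquad\text{for all }x\in V,\ w\in U^{(n)} .
\end{equation}
The set $C=\conv U$ is open. Let $u$ and $c$ be given by Lemma
\ref{segment}. Since $C$ is open, $\theta c\in C$ for some $\theta>1$. So $c$
is a combination of points of $U$ with positive coefficients whose sum is
less than $1$.

Define $F:V\to\R^n$ by
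$$F(x)=\big(h(x+ju+ic)\big)_{0\le j\le L,\ 0\le i\le d-1}.$$
By Corollary \ref{cara} there are $x\in V$ and $w\in U^{(n)}$ with
$F(x+c-w)=F(x)$. Together with \eqref{unif}, this gives
$$|h(x+ju+(i+1)c)-h(x+ju+ic)|<1/d\qquad(0\le j\le L,\ 0\le i\le d-1).$$
Summing over $i$, we obtain
\begin{equation}\label{chain}
|h(x+ju+ic)-h(x+ju)|<1\qquad(0\le j\le L,\ 0\le i\le d).
\end{equation}

Color each $j\in\{0,\ldots,L\}$ by an index $l$ with $h_l(x+ju)=1$. There is
a progression $j_0,j_0+k,\ldots,j_0+dk$, with $1\le k\le L$, all of whose
terms have the same color $l$. Put $g=ku+c$. Then $g\in K$, and by
\eqref{chain}
$$h_l(x+j_0u+ig)=h_l\big(x+(j_0+ik)u+ic\big)>0\qquad(0\le i\le d).$$
By Lemma \ref{test}(1), $O\cap T^{-g}O\cap\ldots\cap T^{-dg}O\neq\emptyset$.
\qed

\begin{rem}
Tori are nilmanifolds, so a set which meets all Nil$_d$ Bohr$_0$-sets meets
all Bohr$_0$-sets. Thus Theorem C answers Problem B for finite unions of
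convex sets. If $V$ is locally convex, then $c$ can be taken small and
Corollary \ref{cara} is not needed. It is in the other spaces that the
theorem depends on Theorem E.
\end{rem}

\section{Difference sets of integers: Proof of Theorem D}\label{sec-D}

Put $\alpha=(\alpha_1,\ldots,\alpha_m)$ and $v=(v_1,\ldots,v_m)$. Let
$\pi:\R^m\to\T^m$ be the quotient map, and give $\T^m$ the maximum metric. By
Kronecker's theorem, $\pi(\Z\alpha)$ is dense in $\T^m$. This settles the
case $r=1$, so we assume that $r\ge2$.

Let $B_i$ be the set of points of $\T^m$ at distance less than $\eta/2$ from
some point of $\pi(A_i\alpha)$. These open sets cover $\T^m$. Let
$\rho_1,\ldots,\rho_r$ be a continuous partition of unity such that $\rho_i$
vanishes outside $B_i$. Put
$$F=(\rho_1\circ\pi,\ldots,\rho_{r-1}\circ\pi):\R^m\to\R^{r-1}.$$

Let $U$ be the union of the coordinate axes of $\R^m$, and let
$e_1,\ldots,e_m$ be the standard basis. Then $U$ is star-shaped, and
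$v=\sum_{j}\frac1{2m}(2mv_je_j)$ has the form required in Corollary
\ref{cara}. So there are $x\in\R^m$ and a vector $w$ with at most $r-1$
non-zero coordinates such that $F(x+v-w)=F(x)$.

Since $\sum_i\rho_i=1$, all $r$ functions $\rho_i$ take the same value at
$\pi(x)$ as at $\pi(x+v-w)$. Choose $i$ for which this value is positive.
Then both points lie in $B_i$. So there are $a,a'\in A_i$ such that
$\pi(a\alpha)$ is within $\eta/2$ of $\pi(x)$, and $\pi(a'\alpha)$ is within
$\eta/2$ of $\pi(x+v-w)$, with strict inequalities. For $n=a'-a$ we get
$\|n\alpha_j-v_j\|<\eta$ whenever $w_j=0$.

Finally, if the sets $A_i$ are translates of $S$, then $A_i-A_i=S-S$. \qed

\end{document}
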